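# The growth of automorphic orbits in free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponential growth rate of the set of cyclic words in every automorphic orbit of a free group $F_k$, proving a conjecture of Olive. We deduce that the orbit of every nontrivial, non-primitive element has growth rate $\sqrt{2k-1}$, as Puder and Wu conjectured, and we give an asymptotic formula with an exponentially small relative error. The growth results extend to all finite generating sets and to convex cocompact actions.

## 1. Introduction

Let $F$ be free on $X=\{x_1,\dots,x_k\}$, $k\ge2$, with word length $|\cdot|$. For $w\ne1$, let $\mathcal O(w)$ be the orbit of $w$ under $\operatorname{Aut}(F)$, and let $\mathcal C(w)$ be the set of cyclically reduced words in $\mathcal O(w)$. We ask how fast these two sets grow. The answer involves the following invariants.

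- $\mu(w)$ is the least positive number of occurrences of $x_k^{\pm1}$ in a word of $\mathcal C(w)$.
- For $1\le s<k$, $\nu_s(w)$ is the least positive number of times that a word of $\mathcal C(w)$, read cyclically, switches between the alphabets $\{x_1,\dots,x_s\}^{\pm1}$ and $\{x_{s+1},\dots,x_k\}^{\pm1}$.

### Previous results

Puder and Wu [PW] proved that the primitive elements have growth rate $2k-3$ when $k\ge3$, answering a question of Wicks. For other orbits they made two conjectures.

- The *strong conjecture* says that $\mathcal C(w)$ has growth rate $(2k-3)^{1/\mu(w)}$.
- The *weak conjecture* says that $\mathcal O(w)$ has growth rate $\sqrt{2k-1}$ whenever $w\neq 1$ is not primitive. This is also Problem F40 of [KMS]; see [O, Problem 1.5].

Olive [O] recently disproved the strong conjecture. He proved that the right side of (1) below is a lower bound for the growth rate of $\mathcal C(w)$, and conjectured equality [O, Conjecture 4.12]. He left the weak conjecture open.

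The known upper bounds are weaker or apply only to special words. Every orbit has growth rate below $2k-1$, because orbit-blocking words exist [KOOS]. For $k\geq 3$, the words lying in proper free factors have growth rate $2k-3$ [PW]. If $w$ is a product of squares, then $\mathcal O(w)$ consists of elements of one fixed genus. The counts of Chakraborty, Choi and Nag [CCN], which extend Park's [P], then give the rate $\sqrt{2k-1}$, with an upper bound that has an extra polynomial factor.

### New results

**Theorem A.** For every $w\ne1$, the limit $\gamma(w)=\lim_n\#\{W\in\mathcal C(w):|W|\le n\}^{1/n}$ exists, and
$$\gamma(w)=\max\Big\{(2k-3)^{1/\mu(w)},\ \max_{1\le s<k}(2s-1)^{1/\nu_s(w)}\Big\}.\tag{1}$$

The new part is the upper bound. Counting cyclic words instead of cyclically reduced words changes the count by a factor of at most $n$, so this proves Olive's conjecture. His $\xi_{0,j}$ equals $\nu_{k-j}$ when it is nonzero. It vanishes only for words in proper free factors, and there the first term attains the maximum by Theorem D.

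**Theorem B.** Let $w\ne1$ be non-primitive. Then $\gamma(w)\le\sqrt{2k-3}$, and there are constants $C_0,C_1$ such that, for every $\varepsilon>0$,
$$\#\{v\in\mathcal O(w):|v|=n\}=C_{n\bmod2}\,(2k-1)^{n/2}+O\big((\gamma(w)+\varepsilon)^n\big).$$
We always have $C_0>0$, and $C_1>0$ exactly when some generator has odd exponent sum in $w$. In particular, the weak Puder–Wu conjecture is true.

Call $L:F\to[0,\infty)$ a *geometric length* if $L(g)=d(o,go)$ for an isometric action on a proper geodesic Gromov hyperbolic space whose orbit map is a quasi-isometric embedding. Examples are word length for any finite generating set, and displacement for a convex cocompact action on a proper CAT($-1$) space. For $A\le F$ put
$$\delta(A)=\liminf_{T\to\infty}T^{-1}\log\#\{g\in A:L(g)\le T\}.$$
Let $\delta=\delta(F)$, and let $\delta_r$ be the supremum of $\delta(A)$ over free factors $A$ of rank $r$. Finally, put
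$$\mu_r(w)=\min\{\mu(w),\nu_r(w),\dots,\nu_{k-1}(w)\}\quad(1\le r<k),\qquad \mu_k(w)=\infty.$$

**Theorem C.** Let $L$ be a geometric length, let $w\ne1$, and let $N_w(T)=\#\{W\in\mathcal C(w):L(W)\le T\}$. Then
$$\lim_{T\to\infty}\frac{\log N_w(T)}{T}=h:=\max_{1\le r<k}\frac{\delta_r}{\mu_r(w)}.\tag{2}$$
If $w$ is not primitive, then $h<\delta/2$, and $\#\{v\in\mathcal O(w):L(v)\le T\}\asymp e^{\delta T/2}$ as $T\to\infty$.

**Theorem D.** There is an algorithm that computes $\gamma(w)$ from $w$. The Puder–Wu formula $\gamma(w)=(2k-3)^{1/\mu(w)}$ holds whenever $w$ lies in a proper free factor. It also holds, with probability tending to $1$ as $n\to\infty$, for a uniformly random reduced word of length $n$.

The last assertion is [O, Conjecture 5.5].

### Method

Kenison and Sharp [KS] study a conjugacy class by writing its elements as $gWg^{-1}$. The word $g$ is chosen once but contributes its length twice. This halves the growth exponent and doubles the variance in their central limit theorem.

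We show that an entire automorphic orbit has a hidden form of this repetition. A long subword of a word in $\mathcal C(w)$ either occurs at least $\mu_r(w)$ times, or can be read in a small graph whose components have rank less than $r$ (Proposition 4). Encoding each repeated subword only once gives the sharp upper bound. It follows that finitely many conjugacy classes make up almost all of a non-primitive orbit, so the Kenison–Sharp theorem extends to such orbits (Corollary 6).

We use Stallings folds [S1], Haagerup's inequality [H], and a parsing in the style of Ziv and Lempel [ZL]. The marking operation of Section 3 is related to the replacement quasimorphisms of Hartnick and Schweitzer [HS].

## 2. Preliminaries

Fix a geometric length $L$. Implied constants may depend on $k$, $L$ and $w$. There is a constant $D\geq 1$ such that:

- **(L1)** $L(g^{-1})=L(g)$ and $L(gg')\le L(g)+L(g')$.
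- **(L2)** $D^{-1}|g|-D\le L(g)\le D|g|$.
- **(L3)** $L(gg')\ge L(g)+L(g')-D$ if the product $gg'$ has no cancellation.
- **(L4)** $\#\{g:L(g)\le T\}\asymp e^{\delta T}$ for $T\ge0$, and $\delta>0$.

Property (L3) follows from the Morse lemma, and (L4) is Coornaert's theorem [C, Théorème 7.2].

We have $0=\delta_0\le\delta_1\le\dots\le\delta_k$. For $L=|\cdot|$ and $r\ge1$, we have $\delta_r=\log(2r-1)$. Indeed, $\langle x_1,\dots,x_r\rangle$ attains this value, and an element of a subgroup is at least as long in $X$ as in a Nielsen reduced basis of that subgroup [LS, §I.2]. Hence (2) implies Theorem A.

We need a bound for cosets that is uniform in the subgroup.

**Lemma 1.** Let $A\le F$, $g\in F$, $m\ge1$ and $s>0$. The set $E=\{u\in Ag:|u|=m,\ L(u)\le s\}$ has at most $(m+1)^2e^{\delta(A)s}$ elements.

*Proof.* Haagerup's inequality [H, Lemma 1.4] states that $\|f*f'\|_2\le(m+1)\|f\|_2\|f'\|_2$ when $f$ is supported on words of length $m$. Let $N=|E|>0$, and let $f_j$ be the $j$th convolution power of $1_E*1_{E^{-1}}$. Then
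$$\|f_j\|_1=N^{2j},\qquad \|f_j\|_2\le(m+1)^{2j}N^j.$$
By Cauchy–Schwarz, the support of $f_j$ has at least $(N/(m+1)^2)^{2j}$ elements. It lies in $\{a\in A:L(a)\le2js\}$. Letting $j\to\infty$ gives $\delta(A)s\ge\log(N/(m+1)^2)$. ∎

A *free splitting* is an action of $F$ on a simplicial tree $S$, without inversions and with trivial edge stabilizers. Write $\ell_S$ for translation length. A subgroup is *elliptic* if it fixes a vertex. There are two kinds of standard splittings with one orbit of edges.

- For the HNN splitting with vertex group $\langle x_1,\dots,x_{k-1}\rangle$ and stable letter $x_k$, translation length counts the letters $x_k^{\pm1}$ in a cyclic word.
- For $\langle x_1,\dots,x_s\rangle*\langle x_{s+1},\dots,x_k\rangle$, it counts switches.

**Lemma 2.** Let $S$ be a free splitting and let $v\in\mathcal O(w)$ satisfy $\ell_S(v)>0$. Then $\ell_S(v)\ge\mu_1(w)$. If a free factor of rank at least $r$ is elliptic in $S$, then $r<k$ and $\ell_S(v)\ge\mu_r(w)$.

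*Proof.* Pass to the minimal invariant subtree, and collapse all edges outside one orbit that the axis of $v$ crosses. The translation length stays positive and does not increase. Elliptic subgroups stay elliptic. By Bass–Serre theory, the result is a standard splitting twisted by an automorphism. A vertex group containing a free factor of rank at least $r$ has rank at least $r$, as one sees by abelianizing. The claims follow from the definition of $\mu_r$. ∎

## 3. Long subwords repeat

Fix an odd positive integer $m$. For a cyclically reduced word $W$ of length $n$, let $u_i$ be the subword of $WWW\cdots$ of length $m$ starting at position $i$. Positions are numbered from $0$ and taken modulo $n$. Put
$$\operatorname{occ}(u,W)=\#\{0\le i<n:u_i=u^{\pm1}\}.$$

A *labelled graph* is a graph whose oriented edges carry labels in $X^{\pm1}$, with reversed edges carrying inverse labels. A word is *readable* in it if the word labels a path. A path with reduced label does not backtrack.

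Let $u$ be a reduced word of length $m$ whose middle letter $x$ lies in $X$, and let $t$ be a new letter. To *mark* a labelled graph at $u$, relabel by $t$ the middle edge of every path labelled $u$. For a reduced word $v$, let $\hat v$ be the word obtained by marking an interval labelled $v$.

Suppose $V$ is a set of vertices that includes all vertices of valence at least $3$. Let $\mathcal N(V)$ be the union of the non-backtracking paths of length at most $m$ that start in $V$. After its last visit to $V$, the route of such a path is determined by its next edge. Thus
$$\mathcal N(V)\text{ has at most }m\sum_{p\in V}\deg p\text{ edges}.\tag{3}$$

**Lemma 3.** Suppose $u$ is not readable in $\mathcal N(V)$. Then no path labelled $u$ meets $V$, and marking at $u$ has the following effects.

1. A path with reduced label $v$ and both endpoints in $V$ receives the label $\hat v$.
2. A closed path with cyclically reduced label $W$ receives a cyclically reduced label with exactly $\operatorname{occ}(u,W)$ letters $t^{\pm1}$.

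*Proof.* A path labelled $u$ that meets $V$ lies in $\mathcal N(V)$. So every vertex of a path $\pi$ labelled $u$ is outside $V$ and has valence at most $2$.

Consider a non-backtracking path that is bi-infinite or has both endpoints in $V$. Whenever it crosses the middle edge of $\pi$, it is forced to run along all of $\pi$, in one direction or the other. Its marked edges are therefore exactly the middle edges of the occurrences of $u^{\pm1}$ in its own label. This proves (1). Applied to the periodic extension of the closed path, it gives the count in (2). The new label is cyclically reduced because the substitution $t\mapsto x$ turns it, letter by letter, into $W$. ∎

**Proposition 4.** Let $q=|w|$, and let $W\in\mathcal C(w)$ have length $n>4qm$. For each $1\le r\le k$ there is a labelled graph $\Delta_r$, with at most $(12k+4q+2)m$ edges and no isolated vertices, such that:

- **(a)** the labels of the paths between any two given vertices of $\Delta_r$ lie in one coset $Ag$, where $A$ is a free factor of rank at most $r-1$;
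- **(b)** if $u_i$ is not readable in $\Delta_r$, then $\operatorname{occ}(u_i,W)\ge\mu_r(w)$.

In particular, every $u_i$ is readable in $\Delta_k$.

*Proof.* Put $M=6km$. Choose $\phi\in\operatorname{Aut}(F)$ with $\phi(w)$ conjugate to $W$. After composing with conjugation by a high power of $\phi(x_1x_2)$, we may assume that $|\phi(x_j)|>M$ for all $j$. Write $w=y_1\cdots y_q$ with $y_j\in X^{\pm1}$, and let $v_j$ be the reduced word for $\phi(y_j)$.

*Step 1: stopping a folding sequence.* Let $G_0$ be a wedge of $k$ circles labelled $\phi(x_1),\dots,\phi(x_k)$, with base vertex $*$. A sequence of Stallings folds $G_0\to G_1\to\cdots$ ends at the standard rose [S1]. Each fold identifies two edges that have the same initial vertex and the same label.

Reading labels gives an isomorphism $\pi_1(G_0,*)\to F$, and folds are surjective on $\pi_1$. So reading labels gives an isomorphism $\pi_1(G_j,*)\to F$ for every $j$. In particular, the two edges of each fold have distinct terminal vertices.

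Call a graph *thin* if it has a connected subgraph of rank at least $r$ with at most $M$ edges. The rose is thin and $G_0$ is not. So there is a fold $G\to G'$ in the sequence with $G'$ thin and $G$ not thin.

We claim that $G$ has a connected subgraph $H$ of rank at least $r$ with at most $M+2$ edges. Let $H'\subset G'$ witness thinness. If $H'$ misses the vertex formed by the identification, it lifts isomorphically to $G$. Otherwise, add the folded edge to $H'$ and take the full preimage. This preimage is connected. It has one more edge and one more vertex than its image, so it has the same rank. This proves the claim. By pruning, we may assume that $H$ has no vertices of valence $1$.

Let $V$ consist of $*$ and the vertices of $G$ of valence at least $3$. The graph $G$ is covered by closed paths at $*$ with reduced labels, so only $*$ can have valence $1$. Since $\sum_p(\deg p-2)=2k-2$, we get
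$$|V|\le2k,\qquad \sum_{p\in V}\deg p=2k-2+2|V|\le6k.$$
By (3), $\mathcal N(V)$ has at most $M$ edges. As $G$ is not thin, every component of $\mathcal N(V)$ has rank less than $r$.

Let $H^\circ$ be the union of the edges of $H$ with no endpoint in $V$. This is a forest, because a cycle in $H^\circ$ would be a component of $G$ missing $*$.

*Step 2: recording the cancellation in $v_1\cdots v_q$.* The quotient of the Cayley tree of $F$ by $\langle\phi(w)\rangle$ is a labelled graph with a single cycle. This cycle has $n$ edges and is labelled $W$. Let $\beta$ be the closed path labelled $v_1\cdots v_q$ that starts at the image of $1$, and let $K$ be the image of $\beta$. Then $K$ contains the cycle, and $\beta$ is freely homotopic to the cycle within $K$.

Let $V_K$ consist of the endpoints of the $q$ pieces of $\beta$, together with the vertices of $K$ of valence at least $3$. There are at most $q$ such endpoints, and they include every vertex of valence $1$. Since $\sum_p(\deg p-2)=0$ in $K$, we get
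$$|V_K|\le2q,\qquad \sum_{p\in V_K}\deg p=2|V_K|\le4q.$$
So $\mathcal N(V_K)$ has at most $4qm<n$ edges, and it is a forest.

*Step 3: constructing a splitting.* Let
$$\Delta_r=\mathcal N(V)\sqcup H^\circ\sqcup\mathcal N(V_K).$$
It has at most $2M+2+4qm$ edges. Property (a) holds because the last two parts are forests and the fundamental group of a connected subgraph of $G$ is a free factor.

Suppose that $u=u_i$ is not readable in $\Delta_r$. Inverting $u$ if necessary, assume its middle letter $x$ lies in $X$. Mark both $G$ and $K$ at $u$. The new labels of $G$ define a homomorphism
$$\psi:F\cong\pi_1(G,*)\longrightarrow F*\langle t\rangle.$$
It is injective, because the retraction $t\mapsto x$ is a left inverse. Let $F$ act through $\psi$ on the Bass–Serre tree of the HNN splitting of $F*\langle t\rangle$ with vertex group $F$ and stable letter $t$. By injectivity, this is a free splitting $S$ of $F$.

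No edge of $H$ is marked. Indeed, a path labelled $u$ avoids $V$, and $H$ has no vertices of valence $1$. If the middle edge of that path lay in $H$, the whole path would lie in $H^\circ$. Hence $\pi_1(H)$, a free factor of rank at least $r$, is elliptic in $S$.

By Lemma 3(1) applied to $G$,
$$\psi(\phi(w))=\hat v_1\cdots\hat v_q.$$
By Lemma 3(1) applied to $K$, the same product is the new label of $\beta$. It is therefore conjugate to the new label of the cycle of $K$. Lemma 3(2) now gives
$$\ell_S(\phi(w))=\operatorname{occ}(u,W)>0.$$
Lemma 2 yields (b). When $r=k$ it yields a contradiction, so in that case no such $u$ exists. ∎

## 4. Proof of (2) and Theorem A

### The upper bound

We prove that
$$N_w(T)\le\exp\big(hT+O(\sqrt T\log T)\big).\tag{4}$$
Choose an odd $m$ with $\sqrt T\le m<\sqrt T+2$. Let $W\in\mathcal C(w)$ satisfy $L(W)\le T$. By (L2), its length $n$ is $O(T)$. There are only $e^{O(\sqrt T)}$ words with $n\le4qm$, so assume $n>4qm$. Choose $\Delta_1,\dots,\Delta_k$ as in Proposition 4.

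Let $\rho(i)$ be the least $r\in\{0,\dots,k-1\}$ such that $u_i$ is readable in $\Delta_{r+1}$. If $\rho(i)=r\ge1$, then $u_i$ is not readable in $\Delta_r$, so $\operatorname{occ}(u_i,W)\ge\mu_r(w)$. Since $\delta_r\le h\mu_r(w)$ and $\delta_0=0$, in all cases
$$\delta_{\rho(i)}\le h\operatorname{occ}(u_i,W).$$
Call a position $0\le i<n$ *new* if $u_{i'}\ne u_i^{\pm1}$ for all $0\le i'<i$, and *old* otherwise. Then
$$\sum_{i\text{ new}}\delta_{\rho(i)}L(u_i)\le h\sum_{i\text{ new}}\operatorname{occ}(u_i,W)L(u_i)=h\sum_{i=0}^{n-1}L(u_i).\tag{5}$$

To bound the last sum, let $W_j$ be the cyclic permutation of $W$ starting at $j$. By (L1) and (L3), $L(W_j)\le T+D$. The product $W_j^m=u_ju_{j+m}\cdots u_{j+(n-1)m}$ has no cancellation, so
$$\sum_{a=0}^{n-1}L(u_{j+am})\le m(T+D)+nD.$$
Averaging over $j$ gives the same bound for $\sum_iL(u_i)$. By (5), some $j\in\{0,\dots,m-1\}$ therefore satisfies
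$$\sum_{i\text{ new},\ i\equiv j\ (\mathrm{mod}\ m)}\delta_{\rho(i)}L(u_i)\le hT+O(\sqrt T).\tag{6}$$

Cut $W$ into a prefix of length $j$, consecutive blocks $u_j,u_{j+m},\dots$, and a suffix of length less than $m$. There are $O(\sqrt T)$ blocks. The *scheme* of $W$ consists of:

- the numbers $n$ and $j$, the prefix, the suffix, and the graphs $\Delta_1,\dots,\Delta_k$;
- for each block at an old position $i$, a position $i'<i$ and a sign such that $u_i=u_{i'}^{\pm1}$;
- for each block at a new position $i$, the integers $\rho(i)$ and $s_i=\lfloor L(u_i)\rfloor+1$.

There are $e^{O(m\log m)}$ labelled graphs with $O(m)$ edges and no isolated vertices. The data for one block can be chosen in $O(T)$ ways. So there are $e^{O(\sqrt T\log T)}$ schemes.

The scheme and the new blocks determine $W$, reading from left to right. If $u_i=u_{i'}$ with $i'<i$, each letter of the block copies the letter $i-i'$ places earlier. If $u_i=u_{i'}^{-1}$, the two occurrences are disjoint, since their overlap would be a nonempty reduced word equal to its own inverse. In that case $u_{i'}$ is already known.

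Now fix a scheme. A new block $u_i$ labels a path in $\Delta_{\rho(i)+1}$, and there are $O(m^2)$ choices for the endpoints of this path. By Proposition 4(a) and Lemma 1, there are $O(m^4)e^{\delta_{\rho(i)}s_i}$ choices for $u_i$. By (6), the product of these numbers over all new blocks is at most $\exp(hT+O(\sqrt T\log T))$. Summing over schemes proves (4).

### The lower bound

This adapts the twisting construction of [O, Lemma 4.8]. Fix $1\le r<k$ and a free factor $A_0$ of rank $r$, and put $\ell=\mu_r(w)$. Some element of $\mathcal O(w)$ has translation length $\ell$ in a standard splitting with a vertex group $A$ of rank at least $r$. After applying an automorphism, we may assume that $A_0\le A$. There are two cases.

*The splitting is $F=A*B$.* The orbit contains $v=a_1b_1\cdots a_{\ell/2}b_{\ell/2}$, with all $a_i\in A$ and $b_i\in B$ nontrivial. For $g\in A_0$, let $\tau_g$ be the automorphism that fixes $B$ and sends each $a\in A$ to $g^{-1}ag$. It replaces the coefficient $a_1$ by $g^{-1}a_1g$.

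*The splitting is an HNN extension with stable letter $y$.* The orbit contains an element with cyclically reduced normal form $v=a_1y^{\epsilon_1}\cdots a_\ell y^{\epsilon_\ell}$, where $a_i\in A$ and $\epsilon_i=\pm1$. We may assume $\epsilon_1=1$. Let $\tau_g$ fix $A$ and send $y$ to $gy$. In the cyclic normal form, $a_1$ becomes $a_1g$ if $\epsilon_\ell=1$. If $\epsilon_\ell=-1$, then $a_1\ne1$, and it becomes $g^{-1}a_1g$.

In both cases $L(\tau_gv)\le\ell L(g)+O(1)$. By (L3), the same bound holds for the cyclic reduction of $\tau_gv$.

A conjugacy class determines its cyclic normal form up to rotation. So the class of $\tau_gv$ confines $g$ to at most $\ell$ elements, or to at most $\ell$ cosets of the cyclic centralizer of $a_1$. Each such coset contains $O(T)$ elements with $L\le T$. Hence, for some constants $c,C>0$ and all large $T$,
$$N_w(T)\ge cT^{-1}\#\{g\in A_0:L(g)\le(T-C)/\ell\}.$$
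Thus $\liminf T^{-1}\log N_w(T)\ge\delta(A_0)/\mu_r(w)$. Taking the supremum over $A_0$ and $r$ completes the proof of (2), and so of Theorem A. ∎

## 5. Counting the whole orbit

In this section $w\ne1$ is not primitive. A word containing some generator exactly once is primitive, and a number of switches is always even. Therefore
$$\mu_r(w)\ge2\quad\text{for all }r.\tag{7}$$
Every element of $\mathcal O(w)$ is uniquely a product $gWg^{-1}$ without cancellation, with $W\in\mathcal C(w)$.

*Proof of Theorem B.* By (7) and Theorem A, $\gamma(w)\le\sqrt{2k-3}$. Put $Q=2k-1$. We may assume that $\eta=\gamma(w)+\varepsilon$ is less than $\sqrt Q$. Let $z_j$ be the number of words of length $j$ in $\mathcal C(w)$. By Theorem A, $z_j=O(\eta^j)$.

For a given $W$ and $i\ge1$, exactly $(Q-1)Q^{i-1}$ words $g$ of length $i$ make $gWg^{-1}$ reduced. So the number of elements of length $n$ in $\mathcal O(w)$ is
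$$z_n+\frac{Q-1}{Q}\sum_{j<n,\ j\equiv n\ (2)}z_jQ^{(n-j)/2}.\tag{8}$$
For $\epsilon\in\{0,1\}$ define
$$C_\epsilon=\frac{Q-1}{Q}\sum_{j\equiv\epsilon\ (2)}z_jQ^{-j/2}.$$
This series converges, and its tail from $j=n$ onwards is $O(\eta^nQ^{-n/2})$. The asymptotic formula follows.

If all exponent sums of $w$ are even, the same is true throughout the orbit, and only even lengths occur. If $x_i$ has odd exponent sum, an automorphism $x_i\mapsto x_ix_j$ with $j\ne i$ changes the parity of the length, so both parities occur. ∎

For general $L$ we need a uniform gap.

**Lemma 5.** We have $\delta_{k-1}<\delta$.

*Proof.* Let $z$ be a reduced word containing every reduced word of length $2$, and let $\Omega$ be the set of reduced words that do not contain $z$. Whitehead's lemma states that a cyclic word in a proper free factor has a Whitehead graph that is disconnected or has a cut vertex [S2, Theorem 2.4]. A cyclic word containing $z$ has a complete Whitehead graph. So the cyclic reduction of any element of a proper free factor lies in $\Omega$. Put
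$$Z_n(s)=\sum_{g\in\Omega,\ |g|=n}e^{-sL(g)},\qquad Y_n=\sum_{|g|=n}e^{-\delta L(g)}.$$
By (L2) and (L4), $\sum_{n\le N}Y_n=O(N)$, so $\liminf Y_n<\infty$.

Given $g\in\Omega$ of length $n$ and one of its $n+1$ factorizations $g=g_1g_2$ into subwords, choose letters $y,y'$ such that $g_1yzy'g_2$ is reduced. This insertion increases $L$ by at most a constant. It is boundedly many-to-one, because every occurrence of $z$ in the result overlaps the inserted segment. Hence
$$(n+1)Z_n(\delta)=O(Y_{n+|z|+2}).$$
So $e^{\delta D}Z_n(\delta)<1$ for some $n\ge1$. By continuity, $e^{sD}Z_n(s)<1$ for this $n$ and some $s\in(\delta/2,\delta)$.

By (L3), the sequence $n\mapsto e^{sD}Z_n(s)$ is submultiplicative. It follows that $\sum_{W\in\Omega}e^{-sL(W)}<\infty$. For every proper free factor $A$,
$$\sum_{a\in A}e^{-sL(a)}\le e^{2sD}\sum_{g\in F}e^{-2sL(g)}\sum_{W\in\Omega}e^{-sL(W)}<\infty.$$
Thus $\delta_{k-1}\le s<\delta$. ∎

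*End of the proof of Theorem C.* By (7) and Lemma 5, $h\le\delta_{k-1}/2<\delta/2$. For a reduced product we have $L(gWg^{-1})\ge2L(g)+L(W)-2D$. So (L4) gives
$$\#\{v\in\mathcal O(w):L(v)\le T\}=O\Big(e^{\delta T/2}\sum_{W\in\mathcal C(w)}e^{-\delta L(W)/2}\Big),$$
and the sum converges by (4).

For the lower bound, fix $W\in\mathcal C(w)$. For each $g\in F$ choose a letter $y$ such that $gyWy^{-1}g^{-1}$ is reduced; at most three letters are excluded. These conjugates are distinct, and they satisfy $L\le2L(g)+O(1)$. Now apply (L4). ∎

Suppose next that $F$ acts convex cocompactly on a CAT($-1$) space. Let $\lambda$ and $\sigma^2$ be the mean and variance in the central limit theorem for $d(o,go)$ on the spheres $\{|g|=n\}$. Assume that $d(o,go)-\lambda|g|$ is unbounded. Kenison and Sharp [KS, Theorem 1.2] prove that, for $v$ uniform among the elements of length $n$ in a fixed nontrivial conjugacy class,
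$$\frac{d(o,vo)-\lambda n}{\sqrt n}\longrightarrow N(0,2\sigma^2)\quad\text{in distribution}.\tag{9}$$
Here $n\to\infty$ through the lengths that occur.

**Corollary 6.** If $w\ne1$ is not primitive, then (9) also holds for $v$ uniform among the elements of length $n$ in $\mathcal O(w)$.

*Proof.* By (8) and Theorem B, the probability that $v$ has cyclic length greater than $J$ is $O((\eta/\sqrt Q)^J)$, uniformly in $n$. On the complementary event, the law of $v$ is a mixture of the uniform laws on the elements of length $n$ in finitely many fixed conjugacy classes. Apply (9) to each class, and then let $J\to\infty$. ∎

## 6. Proof of Theorem D

Here $L=|\cdot|$, and we abbreviate $\mu=\mu(w)$, $\mu_1=\mu_1(w)$ and $\nu_s=\nu_s(w)$. By (1), the Puder–Wu formula holds whenever $\mu_1=\mu$. Call $w$ *filling* if it lies in no proper free factor.

We recall Whitehead's theory [LS, §I.4]. The Whitehead graph of a cyclic word $W$ has vertex set $X^{\pm1}$, with an edge from $y$ to $y'^{-1}$ for each cyclic occurrence of $yy'$. Let $c(U)$ be the number of edges leaving $U\subset X^{\pm1}$.

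If $v\in U$ and $v^{-1}\notin U$, the automorphism $(U,v)$ fixes $v$ and sends each letter $y\ne v^{\pm1}$ to $v^{-\epsilon'}yv^{\epsilon}$. Here $\epsilon,\epsilon'\in\{0,1\}$ are the indicators of $y\in U$ and $y^{-1}\in U$. This automorphism changes the number of letters $v^{\pm1}$ in $W$ from $c(\{v\})$ to $c(U)$, and changes no other letter count.

A cyclic word that is not shortest in its orbit is shortened by some $(U,v)$. Any two shortest words in an orbit are joined by length-preserving automorphisms $(U,v)$ and relabellings of the letters.

If $U=U^{-1}$, then $c(U)$ counts the switches between $U$ and its complement. If $U\ne U^{-1}$ and $w$ is filling, then $c(U)$ is a letter count of a word in the orbit, so $c(U)\ge\mu$.

A *pattern* is a finite tree $\mathcal T$ with a map from $X$ to its vertices, such that each edge separates $X$ into two nonempty parts. Attach each generator as a loop at its vertex. The resulting graph has fundamental group $F$. The immersed loop representing $W$ crosses a tree edge $e$ exactly $c_e$ times, where $c_e$ is the number of switches between the two parts.

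Let $F_p$ be generated by the letters at the vertex $p$. Choose an automorphism of each $F_p$. For each oriented tree edge $e$, choose an element $g_e$ in the group at its terminal vertex, and send $e$ to $g_{\bar e}^{-1}eg_e$. The resulting homotopy equivalences define a subgroup $\Gamma_{\mathcal T}\le\operatorname{Out}(F)$. They preserve the cyclic sequence of tree edges crossed by an immersed loop. Contracting edges of $\mathcal T$ can only enlarge $\Gamma_{\mathcal T}$.

**Lemma 7.** Let $w$ be filling, and let $n_0$ be the least length in $\mathcal C(w)$. Let $W\in\mathcal C(w)$, and let $\mathcal T$ be a pattern with $c_e<\min(\mu,2\mu_1)$ for every edge $e$. Put $\kappa=\sum_e3^{c_e}$. Then some cyclic word in $\Gamma_{\mathcal T}W$ has length at most $n_0\mu^\kappa$. If $\mathcal T$ is a single edge and $c_e=\mu_1$, some such word has length $n_0$.

*Proof.* We induct on $\kappa$. We may assume that $W$ is shortest in $\Gamma_{\mathcal T}W$ and that $|W|>n_0$. Then some $(U,v)$ shortens $W$.

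Root $\mathcal T$ at the vertex of $v$. Let $A_e\subset X^{\pm1}$ consist of the generators beyond $e$ and their inverses. Say that $U$ *splits* $e$ if $A_e\cap U$ and $A_e\setminus U$ are both nonempty. Keeping $v$ fixed, choose a shortening set $U$ that splits as few edges as possible. If it splits none, then $(U,v)\in\Gamma_{\mathcal T}$, a contradiction.

Let $e$ be a split edge farthest from the root. Put $A=A_e$, $A_1=A\cap U$ and $A_2=A\setminus U$. The standard inequalities for cuts in a graph give
$$c(A_1)+c(U\cup A)\le c(A)+c(U),\qquad c(A_2)+c(U\setminus A)\le c(A)+c(U).$$
The sets $U\cup A$ and $U\setminus A$ split fewer edges than $U$, so neither of them shortens $W$. Both therefore have cut size greater than $c(U)$, and so $c(A_i)<c(A)<\mu$. It follows that $A_i=A_i^{-1}$, and
$$\mu_1\le c(A_i)<c(A)\qquad(i=1,2).\tag{10}$$
This is impossible when $c(A)=\mu_1$, which proves the last assertion.

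Let $p$ be the far endpoint of $e$. Each generator at $p$, and each branch beyond $p$, belongs entirely to $A_1$ or to $A_2$. Form $\mathcal T^+$ by attaching new edges $e_1,e_2$ at $p$ and moving these generators and branches to the far end of the corresponding $e_i$. Contracting $e_1$ and $e_2$ recovers $\mathcal T$. Let $\mathcal T^-$ be obtained from $\mathcal T^+$ by contracting $e$ instead.

By (10), $\mathcal T^-$ satisfies the hypothesis and has smaller $\kappa$. So some $\theta\in\Gamma_{\mathcal T^-}$ satisfies $|\theta W|\le n_0\mu^{\kappa-1}$. Orient $e,e_1,e_2$ towards the root, and let $g_{e_1},g_{e_2}$ be the corresponding elements in the definition of $\theta$.

Since $c(A)<2\mu_1\le c(A_1)+c(A_2)$, the loop of $W$ or its reverse contains $e_1\bar e_2$. Hence $|g_{e_1}g_{e_2}^{-1}|\le|\theta W|$. Change $\theta$ to $\theta'$ by replacing $g_{e_2}$ with $g_{e_1}$. Each crossing of $e_2$ adds at most $|\theta W|$ letters, so
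$$|\theta'W|\le(1+c(A_2))|\theta W|\le n_0\mu^\kappa.$$
The common element on $e_1$ and $e_2$ can now be placed on $e$. Thus $\theta'\in\Gamma_{\mathcal T^+}\le\Gamma_{\mathcal T}$. ∎

For filling $w$, the number $\mu$ is attained by a shortest word, since shortening automorphisms $(U,v)$ increase no letter count [O, Lemma 3.1]. By Lemma 7, $\mu_1$ is also attained by a shortest word. So both are computable.

*Words in proper free factors.* Whitehead's algorithm finds the smallest free factor $F'$ containing $w$. Suppose it is proper. We may take $F'=\langle x_1,\dots,x_j\rangle$ with $j<k$. If $j=1$, then $w=x_1^a$ and $\mu=\mu_1=|a|$.

If $j\ge2$, let $\mu_1'$ be the invariant $\mu_1$ computed in $F'$. Restricting splittings to $F'$ and applying Lemma 2 gives $\mu_1\ge\mu_1'$. We also have $\mu\le\mu_1'$. This is clear if $\mu_1'$ is a letter count. If it is a number of switches, conjugate one of the two alphabets by $x_k$, which inserts exactly one letter $x_k^{\pm1}$ at each switch. Hence $\mu=\mu_1=\mu_1'$. The Puder–Wu formula holds, and its value is computable because $w$ is filling in $F'$.

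*The algorithm for filling words.* If $k=2$, then $\gamma(w)=1$. Let $k\ge3$, and suppose that $\gamma(w)>(2k-3)^{1/\mu}$. Then $\gamma(w)=(2s-1)^{1/\nu_s}$ for some $s$ with $\nu_s<\mu$. By the symmetry $\nu_i=\nu_{k-i}$, we have $\mu_1=\nu_{s'}$ for some $s'\ge k/2$. So
$$(2k-3)^{1/\nu_s}\ge\gamma(w)\ge(k-1)^{1/\mu_1}.$$
Since $(k-1)^2>2k-3$, this forces $\nu_s<2\mu_1$. Lemma 7 therefore applies to the one-edge pattern that realizes $\nu_s$.

In every case, then, the maximum in (1) is attained by a word of length at most $|w|^{1+3^{|w|}}$. List the words of $\mathcal C(w)$ up to this length using Whitehead's algorithm, and evaluate (1) with the minima taken over that list. The result is $\gamma(w)$. We do not claim that this computes every individual $\nu_s$, which is [O, Problem 5.2].

*Random words.* Let $w$ be a uniformly random reduced word of length $n$. With probability tending to $1$, cyclic reduction removes $o(n)$ letters. By the law of large numbers for Markov chains, with probability tending to $1$ every pair of vertices in the Whitehead graph is joined by $(1+o(1))n/(k(2k-1))$ edges.

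Such a word is filling, by Whitehead's lemma. Moreover, $j(2k-j)>2k-1$ for $2\le j\le2k-2$. So for large $n$,
$$c(U)>c(\{v\})\quad\text{for every letter }v\text{ and every }U\text{ with }2\le|U|\le2k-2.\tag{11}$$
Every non-inner $(U,v)$ therefore increases cyclic length. Thus the shortest cyclic words in the orbit are the relabellings of the cyclic word of $w$, and they all satisfy (11).

If $\mu_1<\mu$, Lemma 7 gives a shortest word and a nonempty proper subset $U=U^{-1}$ with $c(U)=\mu_1<\mu\le c(\{v\})$. This contradicts (11). Hence $\mu_1=\mu$, and the Puder–Wu formula holds. ∎
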